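\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{mthm}{Theorem}
\newtheorem{mpro}[mthm]{Proposition}
\newtheorem*{thmx}{Theorem}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\renewcommand{\theclaim}{\Alph{claim}}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\hO}{\widehat{\Omega}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SV}{SV}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}

\title[A sharp volume--entropy inequality]{A sharp volume--entropy inequality in ${\rm SO}(p,q+1)$-higher Teichm\"uller spaces}
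\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mazzoli and Viaggi bounded from below the product $\delta^p\cdot\vol$ of entropy and volume for convex cocompact representations of closed aspherical $p$-manifold groups in ${\rm SO}(p,q+1)$. We prove a sharp form of their inequality: The volume of the maximal submanifold is at least $(4(1+\delta)/\delta^2)^{p/2}$ times the spherical volume, with equality exactly for Fuchsian representations and for Veronese representations of real, complex, quaternionic, and octonionic hyperbolic lattices. For the total pseudo-Riemannian volume and the simplicial volume, we determine the best constant in the corresponding inequality up to a factor $C^p$, where $C$ is absolute. We also show that entropy $p-1$ characterizes cocompact Fuchsian groups among all convex cocompact groups, of any cohomological dimension.
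\end{abstract}

\maketitle

\section{Introduction}

The volume and the volume entropy $h$ of a closed orientable Riemannian $p$-manifold $\M$ are tied together by three classical results:
\begin{enumerate}[(a)]
\item \emph{Topology:} The product $h^p\cdot\vol$ is at least a dimensional constant times the simplicial volume $\|\M\|$ (Gromov \cite{Gr}).
\item \emph{Sharpness:} If $\M$ carries a negatively curved locally symmetric metric, then this metric minimizes $h^p\cdot\vol$ (Besson, Courtois, and Gallot \cite{BCG95}).
\item \emph{Rigidity:} For $p\ge3$ it is the only minimizer, up to scaling and isometry \cite{BCG95}.
\end{enumerate}

Mazzoli and Viaggi \cite{MV} carried (a) over to the higher Teichm\"uller spaces of ${\rm SO}(p,q+1)$. In this paper we supply the counterparts of (b) and (c). Two features have no Riemannian analog. The $p$-th power of the entropy has to be replaced by a non-homogeneous function, and Fuchsian representations are not the only minimizers.

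\subsection*{Convex cocompact representations}
Throughout, $p\ge2$, $q\ge1$, and $V=\mb{R}^{p,q+1}$ carries a form $\langle\cdot,\cdot\rangle$ of signature $(p,q+1)$. The negative lines of $V$ form the pseudo-hyperbolic space $\mb{H}^{p,q}$. A representation $\rho:\Gamma\to{\rm SO}(p,q+1)$ is \emph{convex cocompact}, in the sense of Danciger, Gu\'eritaud, and Kassel \cite{DGK}, if $\Gamma$ acts properly and cocompactly on a closed properly convex subset of $\mb{H}^{p,q}$ with non-empty interior whose ideal boundary contains no segment. Its \emph{entropy}, introduced by Glorieux and Monclair \cite{GM}, is
\[
\delta_\rho=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma\mid d_{\mb{H}^{p,q}}(o,\rho(\gamma)o)\le R\}.
\]
Here $o$ lies in the convex hull of the limit set, and $d_{\mb{H}^{p,q}}$ is the length of the spacelike segment joining two points, or $0$ if there is none.

Suppose that $\Gamma$ is the fundamental group of a closed orientable aspherical $p$-manifold $\M$. Let $\Omega_\rho\subset\mb{H}^{p,q}$ be the maximal invariant convex domain, and let $\vol_\rho$ be the pseudo-Riemannian volume of $\Omega_\rho/\rho(\Gamma)$. By Seppi, Smith, and Toulisse \cite{SST}, $\rho$ preserves a unique complete spacelike maximal $p$-submanifold $M$. The quotient $\M_\rho=M/\rho(\Gamma)$ is a closed Riemannian manifold homotopy equivalent to $\M$. We call $\rho$ \emph{Fuchsian} if $M$ is totally geodesic. Our starting point is the following.

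\begin{thmx}[{Mazzoli and Viaggi \cite[Theorems 3 and 4]{MV}}]
There is $c(p,q)>0$ such that, for $\M$ and $\rho$ as above,
\[
\delta_\rho^p\cdot\vol_\rho\ge c(p,q)\,\|\M\|.
\]
Moreover $\delta_\rho\le p-1$, with equality if and only if $\rho$ is Fuchsian.
\end{thmx}

They deduce the first inequality from a stronger one, in which $\vol(\M_\rho)$ takes the place of $\vol_\rho$. We begin with that version.

\subsection*{Volume and entropy}
Let $S^\infty$ be the unit sphere of $\ell^2(\Gamma)$. The quotient $S^\infty/\Gamma$ is a classifying space for $\Gamma$. The \emph{spherical volume} $\SV(\M)$ is the infimum of the volumes of the Lipschitz cycles in $S^\infty/\Gamma$ that represent the fundamental class of $\M$. This invariant is due to Besson, Courtois, and Gallot \cite{BCG91}; see also Song \cite{So}. Every metric on $\M$ satisfies $(h^2/4p)^{p/2}\vol\ge\SV(\M)$, and
\begin{equation}\label{eq:BCG}
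\SV(\M)=\left(\frac{h(g_0)^2}{4p}\right)^{p/2}\vol(\M,g_0)
\end{equation}
if $g_0$ is locally symmetric and negatively curved (\cite{BCG91,BCG95}, and \cite{Ru} for the octonionic plane).

The extremal submanifolds are the following. Let $\mb{K}\in\{\mb{R},\mb{C},\mb{H},\mb{O}\}$ have real dimension $d$, let $m\ge2$ (with $m=2$ for $\mb{O}$), and put $p=dm$. Consider the traceless matrices over $\mb{K}$ that are self-adjoint for the Hermitian form of signature $(m,1)$. On this space the form $-{\rm Re}\tr(AB)$ has signature $(p,m+dm(m-1)/2)$. A point of the hyperbolic space $\mb{H}^m_{\mb{K}}$ is a projection onto a negative line, and its traceless part is a negative vector. This embeds $\mb{H}^m_{\mb{K}}$ equivariantly in $\mb{H}^{p,q}$ whenever $q+1\ge m+dm(m-1)/2$. A \emph{Veronese submanifold} is a translate of the image by an isometry.

\begin{mthm}\label{thm:sharp}
Let $\Gamma$ be the fundamental group of a closed orientable aspherical $p$-manifold $\M$. Every convex cocompact representation $\rho:\Gamma\to{\rm SO}(p,q+1)$ satisfies
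\[
\left(\frac{\delta_\rho^2}{4(1+\delta_\rho)}\right)^{p/2}\vol(\M_\rho)\ \ge\ \SV(\M).
\]
Equality holds if and only if $M$ is totally geodesic or a Veronese submanifold.
\end{mthm}

Comments:
\begin{itemize}
\item Suppose that $\M$ is hyperbolic, which is automatic for $p\le3$. If $v_p$ is the volume of the regular ideal simplex, the inequality reads
\[
\left(\frac{p}{1+\delta_\rho}\right)^{p/2}\delta_\rho^p\cdot\vol(\M_\rho)\ \ge\ (p-1)^p\,v_p\,\|\M\|.
\]
It is attained at $\delta_\rho=p-1$ for every $q$, and again at $\delta_\rho=(p-1)/2$ when $q+1\ge p(p+1)/2$.
\item For surfaces we get ${\rm area}(\M_\rho)\ge\pi|\chi(\M)|(1+\delta_\rho)/\delta_\rho^2$. In ${\rm SO}(2,3)$ the second equality case includes the Fuchsian locus of the Hitchin component.
\item The two estimates $h(\M_\rho)\le\sqrt p\,\delta_\rho$ and $h(\M_\rho)\le p-1$ of \cite{MV}, combined with \cite{BCG91}, give the inequality with $\min\{\delta_\rho^2,(p-1)^2/p\}$ in place of $\delta_\rho^2/(1+\delta_\rho)$. Theorem~\ref{thm:sharp} is strictly stronger for every non-Fuchsian $\rho$.
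\item Monod and Py \cite{MP} constructed representations of ${\rm PO}(p,1)$ in ${\rm O}(p,\infty)$ that interpolate between the Fuchsian and the real Veronese ones. They suggest that our function of $\delta_\rho$ is optimal on all of $[(p-1)/2,p-1]$ as $q\to\infty$. We do not prove this.
\end{itemize}

\subsection*{Total volume}
Let $t_0$ be a coordinate function on the unit sphere $\mb{S}^q$, and put
\[
\omega_{p,q}=\int_{\mb{S}^q}\max\{t_0,0\}^p.
\]
This is the ratio $\vol_\rho/\vol(\M_\rho)$ for a Fuchsian representation. No representation strays far from this ratio, however large $q$ is.

\begin{mthm}\label{thm:volumes}
For $\M$ and $\rho$ as in Theorem~\ref{thm:sharp},
\[
e^{-23p}\ \le\ \frac{\vol_\rho}{\omega_{p,q}\vol(\M_\rho)}\ \le\ 1.
\]
\end{mthm}

Theorems~\ref{thm:sharp} and~\ref{thm:volumes} lead to the following form of the inequality of \cite{MV}.

\begin{mthm}\label{thm:total}
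For $\M$ and $\rho$ as in Theorem~\ref{thm:sharp},
\[
\delta_\rho^p\cdot\vol_\rho\ \ge\ e^{-23p}\,\frac{\omega_{p,q}}{\sqrt{p!}}\,(1+\delta_\rho)^{p/2}\,\|\M\|.
\]
For every $p$ and $q$, the statement becomes false if $e^{-23p}$ is replaced by $e^{p}$.
\end{mthm}

One might expect the best constant in the original inequality to be the Fuchsian one. This is false in every signature.

\begin{mpro}\label{pro:bending}
For all $p\ge2$ and $q\ge1$ there are a Fuchsian representation $\rho_0$ and convex cocompact deformations $\rho$, arbitrarily close to $\rho_0$, with $\delta_\rho^p\cdot\vol_\rho<\delta_{\rho_0}^p\cdot\vol_{\rho_0}$.
\end{mpro}

Comments:
\begin{itemize}
\item The lower bound for $\vol_\rho/\vol(\M_\rho)$ in \cite{MV} comes from a thin tube around $M$. Its ratio to $\omega_{p,q}$ decays at least exponentially in $q$.
\item The upper bound in Theorem~\ref{thm:volumes} is the usual estimate for the normal exponential map. The main point is the lower bound, which is in the spirit of the Bourgain--Milman inequality \cite{BM}. A link between that inequality and pseudo-hyperbolic geometry was found by Kuperberg \cite{Ku}.
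\item For $(p,q)=(2,1)$, Mondello and Tholozan \cite{MT} proved that Fuchsian representations minimize $\vol_\rho$. By Proposition~\ref{pro:bending}, this does not survive multiplication by $\delta_\rho^2$.
\item Unlike Theorem~\ref{thm:sharp}, Theorem~\ref{thm:total} does not identify the exact best constant. We have not optimized the number $23$.
\end{itemize}

\subsection*{Entropy rigidity}
The function behind Theorem~\ref{thm:sharp} also removes the topological hypothesis from the rigidity theorem of \cite{MV}.

\begin{mthm}\label{thm:rigidity}
Let $\rho:\Gamma\to{\rm SO}(p,q+1)$ be a convex cocompact representation of an arbitrary infinite group. Then $\delta_\rho=p-1$ if and only if $\rho$ preserves a totally geodesic copy of $\mb{H}^p$ and acts cocompactly on it.
\end{mthm}

Comments:
\begin{itemize}
\item The bound $\delta_\rho\le p-1$ is due to Glorieux and Monclair \cite{GM}. Rigidity was known for closed aspherical $p$-manifold groups, by \cite{GM} and Collier, Tholozan, and Toulisse \cite{CTT} for $p=2$, and by \cite{MV} for all $p$.
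\item The proof in \cite{MV} applies a theorem of Ledrappier and Wang \cite{LW} to the closed manifold $\M_\rho$. Our proof uses no maximal submanifold.
\end{itemize}

\subsection*{A concave potential}
Besson, Courtois, and Gallot map a manifold to $S^\infty$ by taking square roots of Patterson--Sullivan densities. Applied directly to $M$, this construction controls the energy only on average, which is not enough to bound the volume when $p\ge3$. We observe that a power of the total mass of the density is a concave function on the cone over $\Omega_\rho$. We use this function to move each point of $M$ inside the cone, by a proximal map in the sense of Moreau \cite{Mo}. After this correction the sharp energy bound holds at every point (Proposition~\ref{pro:energy}). The curvature estimate needed here includes the non-positivity of $\Ric_M$, recently proved by Moriani, Rungi, and Trebeschi \cite{MRT}. The same estimate drives the proof of Theorem~\ref{thm:volumes}, which is a maximum principle for a Gaussian measure of the cone.

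\section{Cones and maximal submanifolds}

\subsection{Invariant cones}\label{sec:cones}
For $v\in V$ let $f_v=-\langle v,\cdot\rangle$. Let $\rho$ be a convex cocompact representation of a group $\Gamma$ that is not virtually cyclic. We drop $\rho$ from the notation and write $\delta=\delta_\rho$. We use the following facts from \cite{DGK}; see also \cite[\S2]{GM}.

The group $\Gamma$ is hyperbolic, its elements of infinite order are proximal, and its limit set $\Lambda\subset\partial\mb{H}^{p,q}$ is equivariantly homeomorphic to $\partial\Gamma$. The limit set lifts to a cone $\hL$ of non-zero null vectors, with one half-line over each point, such that $\langle\theta,\theta'\rangle<0$ whenever $\theta,\theta'\in\hL$ are not proportional. After multiplying $\rho$ by a character with values in $\{\pm1\}$, which does not change the action on $\mb{H}^{p,q}$, we may assume that $\Gamma$ preserves $\hL$. Let $\hC$ be the convex hull of $\hL$, and set
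\[
C=\{y\in\hC\mid\langle y,y\rangle=-1\},\qquad \hO=\{v\in V\mid f_v>0\text{ on }\hL\}.
\]
Then $\hC=\hL\sqcup\mb{R}_{>0}C$ and $C\subset\hO$. The cone $\hO$ is open and convex, and its dual cone is $\hC\cup\{0\}$. The action of $\Gamma$ on $C$ is proper and cocompact.

Fix $o\in C$. The slice $Z=\{z\in\hC\mid f_o(z)=1\}$ is compact. For $\theta\in Z\cap\hL$, the geodesic ray from $o$ to $\theta$ is
\begin{equation}\label{eq:ray}
y_t=e^{-t}o+\sinh(t)\,\theta\in C,\qquad t\ge0.
\end{equation}

\subsection{The maximal submanifold}
Except in Sections~\ref{sec:densities} and~\ref{sec:rigidity}, we assume from now on that $\Gamma=\pi_1(\M)$ is as in Theorem~\ref{thm:sharp}. Then $\Lambda$ is a $(p-1)$-sphere, and $M$ is the only complete maximal $p$-submanifold with boundary $\Lambda$. It is diffeomorphic to $\mb{R}^p$ and lifts to $C$ (see \cite{SST}). We regard $M$ as a submanifold of $V$, with induced metric $g$, and we take $o\in M$.

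At $x\in M$ we have $V=T_xM\oplus N_x$, where $N_x$ is negative definite, has dimension $q+1$, and contains $x$. Write $v=v^T+v^N$ accordingly. We use the Euclidean product
\[
(v,w)_x=\langle v^T,w^T\rangle-\langle v^N,w^N\rangle
\]
and its norm $|\cdot|_x$, omitting $x$ when it is clear. Norms of tensors are Hilbert--Schmidt norms.

\begin{lem}\label{lem:null}
A non-zero vector in the closure of $\hO$ is either negative or in $\hL$.
\end{lem}

\begin{proof}
Fix $x\in M$. If $\theta,\theta'\in\hL$ have the same tangent part, then $\langle\theta,\theta'\rangle\ge0$ by Cauchy--Schwarz, so $\theta=\theta'$. A continuous injection between $(p-1)$-spheres is onto, so $\theta\mapsto\theta^T$ is a bijection from $\hL$ to $T_xM-\{0\}$. Let $v\ne0$ be in the closure of $\hO$ with $|v^T|\ge|v^N|$, and pick $\theta\in\hL$ with $\theta^T=v^T$. Then $0\ge\langle v,\theta\rangle=|\theta^N|^2-(v^N,\theta^N)$ and $|v^N|\le|\theta^N|$. This forces $v=\theta$.
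\end{proof}

In particular, $\hO$ is the cone over a lift of $\Omega_\rho$.

Let $\mb{I}$ be the second fundamental form of $M$ \emph{in $V$}. For $a\in N_x$ define $A_a$ by $\langle A_au,u'\rangle=(\mb{I}(u,u'),a)$. The flat derivatives of a normal field $a$ and a tangent field $b$ are
\begin{equation}\label{eq:weingarten}
D_ua=A_au+\nabla^\perp_ua,\qquad D_ub=\nabla_ub+\mb{I}(u,b).
\end{equation}
We have $A_x={\rm Id}$, and maximality says that $\tr A_n=0$ for $n\perp x$. Thus, on $M$,
\begin{equation}\label{eq:linear}
\nabla f_v=-v^T,\qquad\nabla^2f_v=A_{v^N},\qquad\Delta f_v=pf_v.
\end{equation}
Choose orthonormal bases $e_1,\dots,e_p$ of $T_xM$ and $x,n_1,\dots,n_q$ of $N_x$. Put $B_\alpha=A_{n_\alpha}$ and $S={\rm Id}+\sum_\alpha B_\alpha^2$. Then $\langle Su,u\rangle=\sum_i|\mb{I}(e_i,u)|^2$, and the Gauss equation gives
\begin{equation}\label{eq:gauss}
\Ric_M=S-p\,{\rm Id}\ge-(p-1)\,{\rm Id}.
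\end{equation}
We also use the comparison $d_M\le d_{\mb{H}^{p,q}}$ of \cite[Theorem 1]{MV}, that is,
\begin{equation}\label{eq:distance}
f_x(y)\ge\cosh d_M(x,y),\qquad x,y\in M.
\end{equation}

\subsection{A curvature estimate}
Curvature enters our arguments through the quadratic form on $V$ given by
\[
\mc{Q}_x(v)=|A_{v^N}|^2+\langle Sv^T,v^T\rangle.
\]

\begin{lem}\label{lem:curvature}
We have $\mc{Q}_x(v)\le p\,|v|_x^2$. The trace of $\mc{Q}_x$ with respect to $(\cdot,\cdot)_x$ is at most $2p^2$.
\end{lem}

\begin{proof}
Simons' identity for $M$ (\cite{I}, \cite[Corollary 2.2.6]{MRT}) reads
\[
\Delta B_\alpha=-pB_\alpha+\sum_\beta\tr(B_\alpha B_\beta)B_\beta+\sum_\beta[B_\beta,[B_\beta,B_\alpha]],
\]
where $\Delta B_\alpha$ is the $\alpha$-th component of the rough Laplacian of $\mb{I}$. Hence
\begin{equation}\label{eq:simons}
\tr(B_1\,\Delta B_1)\ge|B_1|^2\,(|B_1|^2-p).
\end{equation}
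By cocompactness, $|A_n|^2$ has a maximum over all $x\in M$ and all unit normals $n\perp x$. Take $n_1$ to be a maximizer. There the left side of \eqref{eq:simons} is non-positive, so the maximum is at most $p$. For $a=rx+n$ with $n\perp x$, we get $|A_a|^2=pr^2+|A_n|^2\le p|a|^2$.

It remains to see that $S\le p\,{\rm Id}$, which also bounds $\tr\mc{Q}_x=2\tr S$. By \eqref{eq:gauss} this is the inequality $\Ric_M\le0$ of \cite[Theorem A]{MRT}. For completeness we check it in our cocompact case. Let $u=e_1$ maximize $\ell=\sum_\alpha|B_\alpha u|^2$ on the unit tangent bundle, so that $\sum_\alpha B_\alpha^2u=\ell u$. The maximum principle and Simons' identity give
\begin{align*}
0\ge\sum_\alpha\langle(\Delta B_\alpha)u,B_\alpha u\rangle
={}&-p\ell+\ell^2+\sum_{\alpha,\beta}\tr(B_\alpha B_\beta)\langle B_\alpha u,B_\beta u\rangle\\
&+\sum_{\alpha,\beta}|B_\beta B_\alpha u|^2-2J,
\end{align*}
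where $J=\sum\langle B_\alpha B_\beta u,B_\beta B_\alpha u\rangle\le\sum|B_\beta B_\alpha u|^2$. Put $t_{ijk}=\sum_\alpha\langle B_\alpha e_i,e_j\rangle\langle B_\alpha u,e_k\rangle$. The first double sum equals $\sum t_{ijk}^2$, and $J=\sum t_{ijk}t_{ikj}$. Therefore
\[
p\ell-\ell^2\ge\frac12\sum_{i,j,k}(t_{ijk}-t_{ikj})^2\ge\sum_{i\ge2}(t_{i1i}-t_{ii1})^2\ge\frac{\ell^2}{p-1},
\]
because $\sum_{i\ge2}(t_{i1i}-t_{ii1})=\ell$. So $\ell\le p-1$.
\end{proof}

\section{A concave potential}

\subsection{Densities}\label{sec:densities}
In this subsection $\Gamma$ is any group as in Section~\ref{sec:cones}. For $s>0$, an \emph{$s$-density} is a probability measure $\mu$ on $Z$ such that
\[
\int\phi(\gamma z)\,d\mu(z)=\int\phi(z)\,d\mu(z)
\]
for all $\gamma\in\Gamma$ and all continuous $\phi:\hC\to\mb{R}$ that are homogeneous of degree $-s$. The entropy $\delta$ is the critical exponent of $\sum_\gamma f_o(\gamma o)^{-s}$. It is finite by \cite{GM}, and positive because $\Gamma$ has exponential growth. For $s>\delta$ we define an $s$-density $\mu_s$ by requiring, for $\phi$ as above,
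\[
\int\phi\,d\mu_s=\frac{\sum_\gamma\phi(\gamma o)}{\sum_\gamma f_o(\gamma o)^{-s}}.
\]

The series diverges at $\delta$, by the usual argument. Indeed, $d_{\mb{H}^{p,q}}$ satisfies the triangle inequality on $C$ up to an additive constant \cite[Theorem 1.1]{GM}. Cutting the segment $[o,\gamma o]$ in two and using cocompactness, we see that the orbit counting function satisfies $N(R+R')\le N(R+k)N(R'+k)$ for some $k$. Fekete's lemma then gives $N(R+2k)\ge e^{\delta R}$.

Fix a sequence $s_j\downarrow\delta$ along which $\mu_{s_j}$ converges weakly. The limit $\mu_\delta$ is a $\delta$-density, the Patterson--Sullivan density of \cite{GM}. By divergence it is carried by $Z\cap\hL$. Since $\Gamma$ acts minimally on $\Lambda$, its support is all of $Z\cap\hL$.

The \emph{potential} of an $s$-density $\mu$ is
\[
U(v)=\left(\int f_v^{-s}\,d\mu\right)^{-1/s},\qquad v\in\hO.
\]
It is smooth, $\Gamma$-invariant, and homogeneous of degree $1$. On $C$ it lies between two positive constants. Let $\E_v$ be the expectation for the probability measure $U(v)^sf_v^{-s}\mu$, and put
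\[
v^*=\E_v\left[\frac{z}{f_v(z)}\right]\in\hC,\qquad\Var_v(w)=\E_v\left[\Big\langle\frac{z}{f_v(z)}-v^*,w\Big\rangle^2\right].
\]
Thus $\Var_v(w)$ is the variance of $f_w/f_v$, and $\langle v,v^*\rangle=-1$. Differentiating under the integral sign gives
\begin{align}
d_v\log U(w)&=\E_v[f_w/f_v]=-\langle v^*,w\rangle,\label{eq:first}\\
-D^2_v\log U(w,w)&=\E_v[(f_w/f_v)^2]+s\Var_v(w)\notag\\
&=(d_v\log U(w))^2+(1+s)\Var_v(w).\label{eq:second}
\end{align}
Equivalently, $D_v^2U=-(1+s)\,U(v)\Var_v$. In particular $U$ is concave. The factor $1+s$ is the source of the factor $1+\delta$ in Theorem~\ref{thm:sharp}.

\subsection{Moving the maximal submanifold}
We return to $\Gamma=\pi_1(\M)$. Let $\mu$ be an $s$-density with potential $U$.

\begin{lem}\label{lem:boundary}
The function $U$ tends to $0$ at every point of $\partial\hO$.
\end{lem}

\begin{proof}
By Fatou's lemma it suffices to show that $\int f_v^{-s}d\mu=\infty$ for $v\in\partial\hO$. Suppose that the integral is finite. Choose $\theta\in Z\cap\hL$ with $f_v(\theta)=0$. Then $\mu(\{\theta\})=0$, and $f_v(y_t)=e^{-t}f_v(o)$ along the ray \eqref{eq:ray}.

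Choose $\gamma_t\in\Gamma$ such that $\gamma_ty_t$ stays in a compact subset of $C$. The vectors $\gamma_tv$ are bounded. Otherwise a rescaled subsequence would converge to a non-zero null vector in the closure of $\hO$ that is orthogonal to a point of $C$. By Lemma~\ref{lem:null} this vector would lie in $\hL$, contradicting $C\subset\hO$.

Hence there is $k$ such that $f_{\gamma_tv}\le kf_{\gamma_ty_t}$ on $\hC$ for all $t$. By invariance of $\hC$, we get $f_v\le kf_{y_t}$ on $\hC$. Since $f_{y_t}\to\infty$ pointwise on $Z-\{\theta\}$, dominated convergence gives $\int f_{y_t}^{-s}d\mu\to0$. This is impossible, as $U$ is bounded on $C$.
\end{proof}

For $x\in M$ consider the function
\[
v\longmapsto\log U(v)-\tfrac12|v|_x^2
\]
on $\hO$. Its Hessian is negative definite. It tends to $-\infty$ at infinity, because $U$ grows at most linearly, and at $\partial\hO$, by Lemma~\ref{lem:boundary}. So it has a unique critical point $F(x)$. The map $F:M\to\hO$ is equivariant, and it is smooth by the implicit function theorem. Define a non-negative $\Gamma$-invariant quadratic form on $TM$ by
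\[
\sigma_x(u)=\Var_{F(x)}(d_xF(u)).
\]

\begin{pro}\label{pro:energy}
Write $F(x)=a(x)+b(x)$ with $a$ normal and $b$ tangent. At every point of $M$ we have $|a|^2+|b|^2=1$ and
\begin{equation}\label{eq:energy}
(1+s)\tr_g\sigma+|d\log(U\circ F)|^2+|\nabla^\perp a|^2+|\nabla b|^2=\mc{Q}_x(F(x))\le p.
\end{equation}
\end{pro}

\begin{proof}
By \eqref{eq:first}, the critical point equation is $-\langle F^*,w\rangle=(F,w)_x$ for all $w$. This means
\[
F^*=a-b.
\]
So $-1=\langle F,F^*\rangle=-|a|^2-|b|^2$. Differentiating \eqref{eq:first} along $F$ and using \eqref{eq:weingarten}, we find for $u\in T_xM$
\begin{align*}
-D^2\log U(D_uF,D_uF)&=\langle D_uF^*,D_uF\rangle=\langle D_ua,D_ua\rangle-\langle D_ub,D_ub\rangle\\
&=|A_au|^2-|\nabla_u^\perp a|^2-|\nabla_ub|^2+|\mb{I}(u,b)|^2.
\end{align*}
Substitute \eqref{eq:second} on the left and take the trace. This is the identity in \eqref{eq:energy}. The inequality is Lemma~\ref{lem:curvature}.
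\end{proof}

\section{Volume, entropy, and spherical volume}

In this section we prove Theorem~\ref{thm:sharp}. Put $\kappa=\delta^2/(4(1+\delta))$. We write $U_s$, $F_s$, $\sigma_s$ for the objects attached to $\mu_s$.

\subsection{The inequality}
Let $s>\delta$. For $v\in\hO$ let $\Psi_s(v)\in S^\infty$ be the normalization of the vector $(f_v(\gamma o)^{-s/2})_{\gamma\in\Gamma}$. The map $\Psi_s$ is smooth and equivariant, and
\[
d_v\Psi_s(w)=-\frac s2\left(\frac{f_w}{f_v}-\E_v\Big[\frac{f_w}{f_v}\Big]\right)\Psi_s(v),\qquad|d_v\Psi_s(w)|^2=\frac{s^2}4\Var_v(w).
\]
So $\Psi_s\circ F_s$ descends to a map $\M_\rho\to S^\infty/\Gamma$ that represents the fundamental class and pulls the metric back to $s^2\sigma_s/4$. By the inequality of arithmetic and geometric means and Proposition~\ref{pro:energy},
\begin{equation}\label{eq:chain}
\SV(\M)\le\left(\frac s2\right)^p\int_{\M_\rho}\sqrt{{\det}_g\sigma_s}\le\left(\frac{s^2}{4(1+s)}\right)^{p/2}\vol(\M_\rho).
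\end{equation}
Letting $s\downarrow\delta$ proves the inequality.

\subsection{The homogeneous examples}\label{sec:examples}
Let $X=G/K$ be a $p$-dimensional rank one symmetric space of non-compact type, with $G$ connected. Its positive restricted roots are $\alpha$ in the real hyperbolic case, and $\alpha,2\alpha$ otherwise. We use the Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{He}. It says that the irreducible finite-dimensional complex representations with a non-zero $K$-fixed vector are classified by their highest restricted weight $k\alpha$. Here $k$ ranges over the non-negative integers, and must be even if $2\alpha$ is a root. The $K$-fixed vectors form a line.

The case $k=1$ is the standard representation of ${\rm SO}(p,1)$. The case $k=2$ is the representation on traceless self-adjoint matrices. In both cases the orbit of a unit $K$-fixed vector $o$ is maximal, because its mean curvature vector in $\mb{H}^{p,q}$ is $K$-fixed and orthogonal to $o$. These orbits are the totally geodesic and the Veronese submanifolds. Cocompact lattices of $G$ are projective Anosov with negative limit set in these representations, hence convex cocompact \cite[Theorem 1.24]{DGK}.

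Suppose that $M$ is one of these orbits. Let $g_0$ be the symmetric metric for which $\alpha$ has norm one, and let $h_0$ be its volume entropy. The function $f_o$ is comparable to $e^{kd_{g_0}(o,\cdot)}$, so $\delta=h_0/k$. For a highest weight vector $\theta\in\hL$ we have $f_\theta=e^{k\beta}$, where $\beta$ is a Busemann function of $g_0$. Hence $\Delta_{g_0}f_\theta=k(k+h_0)f_\theta$. Comparing with \eqref{eq:linear} gives
\[
g=\frac{k(k+h_0)}p\,g_0,\qquad\text{so}\qquad\kappa\,g=\frac{h_0^2}{4p}\,g_0.
\]
By \eqref{eq:BCG}, equality holds in Theorem~\ref{thm:sharp}.

\subsection{The equality case}
Assume now that $\SV(\M)=\kappa^{p/2}\vol(\M_\rho)$. We show in four steps that $M$ is one of the above examples.

\begin{claim}\label{cl:identity}
On $M$ we have $F_\delta(x)=x$, $U_\delta=1$, and $\sigma_\delta=g/(1+\delta)$.
\end{claim}

\begin{proof}[Proof of Claim A]
The potentials $U_{s_j}$ converge to $U_\delta$ with all derivatives on compact subsets of $\hO$. Non-degenerate critical points are stable, so $F_{s_j}\to F_\delta$ in $C^1$ on compact sets. Hence \eqref{eq:chain} also holds for $s=\delta$, where it is a chain of equalities. It follows that $\sigma_\delta=g/(1+\delta)$. By \eqref{eq:energy}, the function $U_\delta\circ F_\delta$ is constant, the fields $a$ and $b$ are parallel, and $\mc{Q}_x(F_\delta(x))=p$.

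The tangent bundle of $M$ has no proper non-zero parallel subbundle. Otherwise, by de Rham's theorem, $M$ would be a product of two complete contractible manifolds of positive dimension. It would then contain an isometric Euclidean quadrant, although it is Gromov hyperbolic. In particular $b=0$.

Write $a=rx+n$ with $n\perp x$. The field $x$ is parallel in the normal bundle, so $n$ is parallel too. The equality $\mc{Q}_x(a)=p$ gives $|A_n|^2=p|n|^2$. If $n\ne0$, take $n_1=n/|n|$. Then $|B_1|^2=p$ everywhere, and \eqref{eq:simons} gives $0=\frac12\Delta|B_1|^2\ge|\nabla B_1|^2$. The eigenspaces of the non-zero traceless tensor $B_1$ would be proper parallel subbundles. So $n=0$ and $F_\delta(x)=\pm x$. The sign is positive because $F_\delta(x)\in\hO$. Finally, $U_\delta(o)=1$.
\end{proof}

For $x\in M$ and $z\in\hC$ put
\[
\eta(x,z)=\frac{|z^T|_x^2}{f_z(x)^2}=|\nabla\log f_z|^2(x).
\]
This function is $\Gamma$-invariant and homogeneous of degree $0$ in $z$, hence bounded.

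\begin{claim}\label{cl:constant}
For each $x\in M$, the function $\eta(x,\cdot)$ takes a single value $c(x)$ on $\hL$.
\end{claim}

\begin{proof}[Proof of Claim B]
For small $|t|$ let $\psi_{s,t}(x)\in L^2(\mu_s)$ be the normalization of $f_x^{-s/2}(1+t\eta(x,\cdot))$. The metric pulled back by $\psi_{s,t}$ is $\Gamma$-invariant. Let $\mc{A}(s,t)$ be the volume that it gives to $\M_\rho$. For $s>\delta$, the natural identification of $L^2(\mu_s)$ with $\ell^2(\Gamma)$ turns $\psi_{s,t}$ into an equivariant map to $S^\infty$. So $\mc{A}(s,t)\ge\SV(\M)$. The pulled-back metric is expressed through $\mu_s$-integrals of functions that are continuous in $(s,x,z)$. Passing to the limit along $s_j$, we get $\mc{A}(\delta,t)\ge\SV(\M)$.

By Claim~\ref{cl:identity}, the map $\psi=\psi_{\delta,0}$ is $x\mapsto f_x^{-\delta/2}$, and it pulls the metric back to $\kappa g$. Thus $\mc{A}(\delta,\cdot)$ has a minimum at $t=0$. Using \eqref{eq:linear}, we compute
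\[
\dot\psi:=\partial_t\psi_{\delta,t}|_{t=0}=(\eta-\E_x\eta)\,\psi,\qquad\Delta\psi=\frac\delta2\left(\Big(1+\frac\delta2\Big)\eta-p\right)\psi.
\]
The $1$-form $(d\psi,\dot\psi)_{L^2}$ is $\Gamma$-invariant, so we may integrate by parts on $\M_\rho$:
\[
0=\kappa^{1-p/2}\,\partial_t\mc{A}(\delta,0)=\int_{\M_\rho}(d\psi,d\dot\psi)_{L^2}=-\frac\delta2\Big(1+\frac\delta2\Big)\int_{\M_\rho}\E_x\big[(\eta-\E_x\eta)^2\big].
\]
The claim follows, since $\mu_\delta$ has support $Z\cap\hL$.
\end{proof}

Let $W$ be the span of $\hL$, which is also the span of $M$. It contains $T_oM$, so $W^\perp$ is negative definite and $W$ is non-degenerate of positive index $p$.

\begin{claim}\label{cl:symmetric}
There is a connected simple group $G<{\rm O}(W)$ of real rank one, irreducible on $W$ and containing proximal elements, which acts transitively on $M$ with maximal compact stabilizers.
\end{claim}

\begin{proof}[Proof of Claim C]
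Consider the real algebraic cone
\[
Y=\{v\in V\mid\langle v,v\rangle=0\text{ and }|v^T|_x^2=c(x)f_v(x)^2\text{ for all }x\in M\}.
\]
It contains $\hL$ by Claim~\ref{cl:constant}. If $v\in Y$ and $f_v(x)=0$, then $v$ is a null vector of $N_x$, so $v=0$. Thus for $v\in Y-\{0\}$ the function $f_v$ has constant sign on $M$. If the sign is positive, then $f_v\ge0$ on $\hL$, and $v\in\hL$ by Lemma~\ref{lem:null}. Therefore $Y=\hL\cup(-\hL)\cup\{0\}$.

The stabilizer of $Y$ in ${\rm O}(W)$ is a real algebraic group, so it has finitely many components. Let $G$ be its identity component. The group $\Gamma$ acts faithfully on $W$, and $\Gamma_0=\Gamma\cap G$ has finite index in $\Gamma$. Since $G$ preserves $\Lambda$, it preserves $M$ by uniqueness. It acts properly on $M$, because $x\mapsto T_xM$ is an equivariant map to the Riemannian symmetric space of ${\rm O}(W)$. Hence $\Gamma_0$ is a cocompact lattice in $G$.

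Let $w$ be a non-zero vector in a $\Gamma_0$-invariant subspace of $W$. Repelling fixed points are dense in $\Lambda$, so some $\gamma\in\Gamma_0$ has a repelling point that is not orthogonal to $w$. Then $\gamma^n[w]$ converges to a point of $\Lambda$. By minimality the subspace contains $\hL$. So $G$ is irreducible, and its Lie algebra is reductive. A central element of the Lie algebra commutes with a proximal element, so it has a real eigenvalue. It is then a scalar in $\mathfrak{so}(W)$, hence zero. Thus $G$ is semisimple.

The symmetric space $G/K$ is quasi-isometric to $\Gamma_0$, so it has rank one. Its dimension is the cohomological dimension $p$ of $\Gamma_0$. The stabilizers of points of $M$ are compact, so all orbits have dimension at least $p$. Therefore $G$ is transitive on $M$ and the stabilizers are conjugate to $K$. A compact normal factor of $G$ acts trivially on $M$, hence on $W$. So $G$ is simple.
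\end{proof}

Since $G$ contains proximal elements, its commutant in ${\rm End}(W)$ is $\mb{R}$. Thus $W\otimes\mb{C}$ is irreducible, and the invariant form on $W$ is unique up to scale. We may take $K$ to fix $o$. Then $W\otimes\mb{C}$ is one of the representations in Section~\ref{sec:examples}, with highest weight $k\alpha$ for some $k\ge1$.

\begin{claim}
We have $k\le2$.
\end{claim}

\begin{proof}[Proof of Claim D]
Let $W_j$ be the weight space of $j\alpha$. The sum $\bigoplus_{j>0}W_j$ is totally isotropic, so its dimension is at most $p$. By the representation theory of $\mathfrak{sl}_2$, we have $W_j\neq0$ for $|j|\le k$. Let $\theta$ span $W_k$, and let $\mathfrak{n}^-$ be the sum of the negative root spaces. The stabilizer of $W_k$ is the parabolic subgroup opposite to $\mathfrak{n}^-$, so $\mb{R}\theta\oplus\mathfrak{n}^-\theta$ has dimension $p$.

In the real hyperbolic case this space lies in $W_k\oplus W_{k-1}$. If $k\ge3$, adding $W_{k-2}$ gives a totally isotropic subspace of dimension greater than $p$. In the other cases it lies in $W_k\oplus W_{k-1}\oplus W_{k-2}$. There $k$ is even, and if $k\ge4$, adding $W_{k-3}$ gives the same contradiction.
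\end{proof}

Hence $M$ is totally geodesic or a Veronese submanifold. This completes the proof of Theorem~\ref{thm:sharp}.

\section{Total volume}

It is convenient to compute $\vol_\rho$ on the cone, with a Gaussian weight. Put
\[
\mc{V}=(2\pi)^{-(q+1)/2}\int_{\hO/\Gamma}e^{\langle v,v\rangle/2}\,dv,\qquad m_p=\frac1{\sqrt{2\pi}}\int_0^\infty r^pe^{-r^2/2}\,dr.
\]
Use polar coordinates in $\hO$ for $\mc{V}$, and in $\mb{R}^{q+1}$ for $m_p$. The radial integrals agree, so
\begin{equation}\label{eq:polar}
\frac{\mc{V}}{m_p}=\frac{\vol_\rho}{\omega_{p,q}}.
\end{equation}

\subsection{The upper bound}
For $v\in\hO$, the function $f_v$ is at least a positive multiple of $f_o$ on $M$. By \eqref{eq:distance} it has a minimum at some $x\in M$. By \eqref{eq:linear}, $v\in N_x$ and $A_v\ge0$. The map $(x,a)\mapsto a$ from the normal bundle to $V$ has Jacobian $|\det A_a|$, by \eqref{eq:weingarten}. The area formula gives
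\begin{equation}\label{eq:upper}
\mc{V}\le\int_{\M_\rho}\int_{\{a\in N_x\mid A_a\ge0\}}\det(A_a)\,\frac{e^{-|a|^2/2}}{(2\pi)^{(q+1)/2}}\,da\,dx.
\end{equation}
Write $a=rx+n$ with $n\perp x$. If $A_a\ge0$, then $r\ge0$ and $\det A_a\le r^p$, since $\tr A_a=pr$. Thus $\mc{V}\le m_p\vol(\M_\rho)$, which is the upper bound in Theorem~\ref{thm:volumes}.

\subsection{A Gaussian maximum principle}
For $x\in M$ and $\lambda>0$ set
\[
P(x,\lambda)=(2\pi)^{-(p+q+1)/2}\int_{\hO}e^{-|v-\lambda x|_x^2/2}\,dv.
\]
This function is smooth, positive, and $\Gamma$-invariant. Let $\xi$ be a standard Gaussian vector of $(V,|\cdot|_x)$ conditioned on the event $\lambda x+\xi\in\hO$, which has probability $P(x,\lambda)$. Put $\xi_0=(\xi,x)_x$.

Since $\hO$ is convex, the Brascamp--Lieb inequality \cite{BL} gives
\begin{equation}\label{eq:poincare}
\Var\phi(\xi)\le\E|d\phi(\xi)|^2
\end{equation}
for every polynomial $\phi$. For a random vector, $\Var$ denotes the sum of the variances of its coordinates.

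\begin{lem}\label{lem:moments}
For all $x$ and $\lambda$ we have:
\begin{enumerate}
\item $\partial_\lambda\log P=\E\xi_0\ge0$.
\item $\E|\xi^T|^2\le p-\frac\lambda2\E\xi_0$. In particular, $\E\xi_0\le2p/\lambda$.
\item $\E\mc{Q}_x(\xi)\le2p\,(p-\log P)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The identity follows by differentiation. The sets $\hO-\lambda x$ increase with $\lambda$, which gives the sign.

(2) Since $\hO$ is a cone, $t^{p+q+1}\int_{\hO}e^{-|tv-\lambda x|^2/2}dv$ does not depend on $t>0$. Differentiating at $t=1$, we get
\begin{equation}\label{eq:scaling}
\big(\E|\xi^T|^2-p\big)+\big(\E|\xi^N|^2-(q+1)\big)=-\lambda\,\E\xi_0.
\end{equation}
Let $\zeta$ be an unconditioned standard Gaussian vector, and let $\zeta_t=\sqrt{1-t}\,\zeta^T+\sqrt{1+t}\,\zeta^N$. The centered Gaussian process $(\langle\zeta_t,\theta\rangle)_{\theta\in\hL}$ has covariance
\[
(\theta,\theta')_x-t\,\langle\theta,\theta'\rangle.
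\]
Its variances do not depend on $t$, and its covariances are non-decreasing in $t$. By Slepian's inequality \cite{Sl}, the probability that $\langle\zeta_t,\theta\rangle\le\lambda f_x(\theta)$ for all $\theta\in\hL$ is non-decreasing in $t$. Up to a null set, this is the event $\lambda x+\zeta_t\in\hO$. Differentiating the density of $\zeta_t$ at $t=0$ gives
\[
\E|\xi^T|^2-p\le\E|\xi^N|^2-(q+1).
\]
Together with \eqref{eq:scaling}, this proves (2).

(3) Let $\bar\xi=\E\xi$. Jensen's inequality gives $e^{|\bar\xi|^2}\le\E e^{(\xi,\bar\xi)}\le e^{|\bar\xi|^2/2}/P$, so $|\bar\xi|^2\le-2\log P$. By \eqref{eq:poincare}, the covariance matrix of $\xi$ is at most the identity. Hence $\E\mc{Q}_x(\xi)\le\tr\mc{Q}_x+\mc{Q}_x(\bar\xi)$, and Lemma~\ref{lem:curvature} applies.
\end{proof}

\begin{pro}\label{pro:gaussian}
For all $x\in M$ and $\lambda>0$,
\[
\sqrt{p-\log P(x,\lambda)}\le\sqrt p+\frac{4\sqrt2\,p}\lambda.
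\]
In particular, $P(x,3\sqrt p)\ge e^{-15p/2}$.
\end{pro}

\begin{proof}
For fixed $v$ and $\lambda$, the exponent in the definition of $P$ is the following function on $M$:
\[
L=-\tfrac12|v-\lambda x|_x^2=-|\nabla f_v|^2+\lambda f_v+\tfrac12\langle v,v\rangle-\tfrac12\lambda^2.
\]
Bochner's formula, with \eqref{eq:linear} and \eqref{eq:gauss}, gives $\Delta|\nabla f_v|^2=2\mc{Q}_x(v)$. We differentiate $L$ and then substitute $v=\lambda x+\xi$:
\[
\nabla L=\lambda\xi^T+2A_{\xi^N}\xi^T,\qquad\Delta L=-p\lambda^2-3p\lambda\xi_0-2\mc{Q}_x(\xi).
\]
Let $y(\lambda)=\max_x(-\log P(x,\lambda))$, and let $x$ realize the maximum. At $x$ we have $0\le\Delta\log P=\Var(\nabla L)+\E\Delta L$. Since $\E\xi_0\ge0$, it follows that $\Var(\nabla L)\ge p\lambda^2$.

The coordinates of $A_{\xi^N}\xi^T$ are $(\mb{I}(e_i,\xi^T),\xi^N)$. Applying \eqref{eq:poincare} to each of them gives $\Var(A_{\xi^N}\xi^T)\le\E\mc{Q}_x(\xi)$. The triangle inequality and Lemma~\ref{lem:moments} now yield
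\[
\lambda\sqrt p\le\lambda\sqrt{p-\tfrac\lambda2\E\xi_0}+2\sqrt{\E\mc{Q}_x(\xi)}\le\lambda\sqrt p-\frac{\lambda^2\,\E\xi_0}{4\sqrt p}+2\sqrt{2p(p+y)}.
\]
So $\E\xi_0\le8\sqrt2\,p\sqrt{p+y}/\lambda^2$ at $x$.

The function $y$ is locally Lipschitz. Where it is differentiable, $y'=-\E\xi_0$, evaluated at any maximizer. Therefore $(\sqrt{p+y})'\ge-4\sqrt2\,p/\lambda^2$ almost everywhere. Since $M$ lies in the open cone $\hO$ and $\M_\rho$ is compact, $y(\lambda)\to0$ as $\lambda\to\infty$. Integrating from $\lambda$ to $\infty$ proves the proposition.
\end{proof}

\subsection{The lower bound}
Define a $\Gamma$-invariant function on $M\times\hO$ by
\[
k(x,v)=\begin{cases}e^{-\sqrt p\,f_v(x)}&\text{if }v-\sqrt p\,x\in\hO,\\0&\text{otherwise.}\end{cases}
\]
We integrate it in both orders. Let $b_p$ be the volume of the unit ball of $\mb{R}^p$.

First fix $v$. If $k(x_0,v)>0$ for some $x_0$, then $f_v\ge\sqrt p\,f_{x_0}$ on $M$. By \eqref{eq:distance}, \eqref{eq:gauss}, and Bishop's comparison theorem,
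\[
\int_Mk(x,v)\,dx\le p\,b_p\int_0^\infty e^{-p\cosh r}\sinh^{p-1}r\,dr\le p\,b_p\int_0^\infty e^{-pu}u^{p-1}\,du\le b_p.
\]

Next fix $x$ and take $\lambda=3\sqrt p$. For $v=4\sqrt p\,x+\xi$, the condition $k(x,v)>0$ says that $\lambda x+\xi\in\hO$. Moreover,
\[
\tfrac12\langle v,v\rangle-\sqrt p\,f_v(x)\ge-\tfrac12|v|_x^2-\sqrt p\,f_v(x)=-\tfrac12|\xi|^2-5\sqrt p\,\xi_0-12p.
\]
Lemma~\ref{lem:moments} gives $\E\xi_0\le\frac23\sqrt p$. By Jensen's inequality and Proposition~\ref{pro:gaussian},
\begin{align*}
(2\pi)^{-(q+1)/2}\int_{\hO}k(x,v)\,e^{\langle v,v\rangle/2}\,dv&\ge(2\pi)^{p/2}P(x,\lambda)\,e^{-5\sqrt p\,\E\xi_0-12p}\\
&\ge(2\pi)^{p/2}e^{-23p}.
\end{align*}

Fubini's theorem on $(M\times\hO)/\Gamma$ gives $b_p\mc{V}\ge(2\pi)^{p/2}e^{-23p}\vol(\M_\rho)$. Finally,
\[
(2\pi)^{p/2}=b_p\int_0^\infty r^{p+1}e^{-r^2/2}\,dr=\sqrt{2\pi}\,b_p\,m_{p+1}\ge b_p\,m_p.
\]
By \eqref{eq:polar}, this completes the proof of Theorem~\ref{thm:volumes}.

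\subsection{Proof of Theorem~\ref{thm:total}}
We need to compare spherical and simplicial volume. The argument is that of \cite{Gr} and \cite{BCG91}, with the Cauchy--Schwarz inequality applied after antisymmetrization.

\begin{lem}\label{lem:simplicial}
We have $\|\M\|\le2^p\sqrt{p!}\,\SV(\M)$.
\end{lem}

\begin{proof}
Let $c:\Gamma^{p+1}\to[-1,1]$ be an invariant alternating cocycle, extended multilinearly to $\ell^1(\Gamma)$. On the affine hyperplane of vectors of sum $1$, consider the $p$-form whose value at $\nu$ is $p!\,c(\nu,\cdot,\dots,\cdot)$. By the cocycle identity it does not depend on $\nu$, so it is closed. Its integral over the affine simplex with vertices $\gamma_0,\dots,\gamma_p$ is $c(\gamma_0,\dots,\gamma_p)$. Its pull-back under $u\mapsto u^2$ is therefore a closed form on $S^\infty/\Gamma$ representing $[c]$.

At $u_0\in S^\infty$, the value of this form on orthonormal tangent vectors $u_1,\dots,u_p$ is
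\[
\frac{2^p}{p+1}\sum_{\gamma_0,\dots,\gamma_p}c(\gamma_0,\dots,\gamma_p)\,\Big(\prod_{j=0}^pu_0(\gamma_j)\Big)\det\big(u_i(\gamma_j)\big)_{i,j=0}^p.
\]
In $\ell^2(\Gamma^{p+1})$ the product has norm $1$ and the determinant has norm $\sqrt{(p+1)!}$. So the absolute value is at most $2^p\sqrt{p!}$, and $\langle[c],[\M]\rangle\le2^p\sqrt{p!}\,\SV(\M)$. By duality \cite{Gr}, the supremum of the left side over $c$ is $\|\M\|$.
\end{proof}

Theorem~\ref{thm:sharp} and Lemma~\ref{lem:simplicial} give $\delta^p\vol(\M_\rho)\ge(1+\delta)^{p/2}\|\M\|/\sqrt{p!}$. The inequality of Theorem~\ref{thm:total} then follows from Theorem~\ref{thm:volumes}.

For a Fuchsian representation, $\delta=p-1$ and $\vol_\rho=\omega_{p,q}v_p\|\M\|$. We have $v_p\le\pi/(p-1)!$ by \cite[Chapter 6]{Th}, and $p^p\le e^pp!$. Therefore
\[
\frac{\sqrt{p!}\;\delta^p\vol_\rho}{\omega_{p,q}(1+\delta)^{p/2}\|\M\|}\le\pi p\Big(1-\frac1p\Big)^p\frac{p^{p/2}}{\sqrt{p!}}\le\frac\pi e\,p\,e^{p/2}<e^p.
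\]
This proves the last assertion of the theorem.

\subsection{Proof of Proposition~\ref{pro:bending}}
Let $(\M,g_0)$ be a closed orientable hyperbolic $p$-manifold with an embedded two-sided totally geodesic hypersurface. Bending gives a smooth path $\rho_t:\Gamma\to{\rm SO}(p,2)\subset{\rm SO}(p,q+1)$ through the Fuchsian representation $\rho_0$. Its derivative is a cocycle with values in $\mb{R}^{p,1}\subset\mathfrak{so}(p,2)$ that is not a coboundary \cite{JM}. For small $t$, the representation $\rho_t$ is convex cocompact \cite{DGK}.

The Jacobi operator $\Delta-p$ is invertible on $\M$. By the implicit function theorem, the invariant maximal submanifolds are the images of $\rho_t$-equivariant embeddings $\iota_t:\mb{H}^p\to\mb{H}^{p,1}$ that depend smoothly on $t$. The tangent part of $\dot\iota_0$ is $\Gamma$-invariant, so we may remove it by precomposing with a flow. Then $\dot\iota_0=\phi\,n$, where $n$ is the unit normal. The induced metric and the shape operator are
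\[
g_t=g_0+t^2g'+O(t^3),\qquad B_t=t\,(\nabla^2\phi-\phi\,{\rm Id})+O(t^2),
\]
for some symmetric tensor $g'$. The tensor $\nabla^2\phi-\phi\,{\rm Id}$ is not identically zero. Otherwise $\phi$ would be the restriction of a linear function, and the cocycle would be a coboundary.

In \eqref{eq:upper}, write $a=rx+n'$ with $n'\perp x$. On the region $1\le r\le2$, $|n'|\le1$, we have $\det A_a=r^p-\frac12r^{p-2}|A_{n'}|^2+O(t^3)$. Elsewhere we keep the bound $r^p$. This gives, for some $\epsilon>0$ and all small $t$,
\[
\vol_{\rho_t}\le(1-\epsilon t^2)\,\omega_{p,q}\vol(g_t).
\]
By \eqref{eq:distance}, $\delta_{\rho_t}\le h(g_t)$. By Katok, Knieper, and Weiss \cite{KKW}, $h^p\cdot\vol$ has zero derivative at $g_0$ along the path $\tau\mapsto g_0+\tau g'$. The metrics $g_t$ and $g_0+t^2g'$ are $(1+O(|t|^3))$-bi-Lipschitz, so $h(g_t)^p\vol(g_t)=(p-1)^p\vol(g_0)+o(t^2)$. Altogether,
\[
\delta_{\rho_t}^p\vol_{\rho_t}\le\big(1-\epsilon t^2+o(t^2)\big)\,\delta_{\rho_0}^p\vol_{\rho_0},
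\]
which proves the proposition.

\section{Entropy rigidity}\label{sec:rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Cocompact lattices of $\mb{H}^p$ have entropy $p-1$. Conversely, assume that $\delta=p-1$. Then $\Gamma$ is not virtually cyclic, so Sections~\ref{sec:cones} and~\ref{sec:densities} apply. Let $U$ be the potential of $\mu_\delta$, and set
\[
\mc{K}=\{w\in V\mid f_w\ge U\text{ on }\hO\}.
\]
This is a closed, convex, $\Gamma$-invariant subset of $\hC$. Since $U$ is concave and homogeneous of degree $1$, \eqref{eq:first} shows that $U(v)v^*\in\mc{K}$ for every $v\in\hO$.

Recall that $\inf_CU>0$. No $\theta\in\hL$ lies in $\mc{K}$, because $f_\theta$ tends to $0$ along the ray \eqref{eq:ray} towards $\theta$. So every $w\in\mc{K}$ has the form $\lambda y$ with $y\in C$ and $\lambda=f_w(y)\ge U(y)$. By cocompactness, $\lambda=\sqrt{-\langle w,w\rangle}$ attains a positive minimum on $\mc{K}$. Multiplying $U$ by a constant, we may assume that the minimum is $1$. It is then attained at a point $y\in C\cap\mc{K}$.

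\begin{claim}\label{cl:minimum}
We have $U(y)=1$ and $y^*=y$. The self-adjoint operator $H$ defined by $\langle Hu,u\rangle=(1+\delta)\Var_y(u)$ satisfies $\langle Hu,Hu\rangle\le\langle Hu,u\rangle$ for all $u\in V$.
\end{claim}

\begin{proof}[Proof of Claim E]
The function $w\mapsto\langle w,w\rangle$ on the convex set $\mc{K}$ is maximal at $y$. Differentiating along segments gives $f_y\ge1$ on $\mc{K}$. Applied to $U(y)y^*$, this gives $U(y)\ge1$. On the other hand, $f_y\ge U$ and $f_y(y)=1$. So $U(y)=1$ and $d_yU=f_y$, that is, $y^*=y$.

Let $v_t=y+tu$ and $w_t=U(v_t)v_t^*\in\mc{K}$. Then $\langle\dot w_t,\cdot\rangle=-D^2_{v_t}U(u,\cdot)$, so $\dot w_0=Hu$. Homogeneity gives $\langle\dot w_t,v_t\rangle=0$, and hence $\langle\ddot w_0,y\rangle=-\langle Hu,u\rangle$. Therefore
\[
0\ge\frac12\frac{d^2}{dt^2}\Big|_{t=0}\langle w_t,w_t\rangle=\langle Hu,Hu\rangle-\langle Hu,u\rangle.\qedhere
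\]
\end{proof}

For $\theta\in\hL$ put $u_\theta=\theta/f_y(\theta)-y$. This vector is orthogonal to $y$, and $\langle u_\theta,u_\theta\rangle=1$. By Claim~\ref{cl:minimum},
\[
H=(1+\delta)\,\E_y\big[\langle u_\theta,\cdot\rangle\,u_\theta\big],\qquad\text{so}\qquad\tr H=1+\delta=p.
\]
The form $\langle H\cdot,\cdot\rangle$ is non-negative, so $H=\sum_{i=1}^k\langle w_i,\cdot\rangle w_i$ with linearly independent vectors $w_i$. Acting on them by a matrix in ${\rm O}(k)$, we may assume that they are pairwise orthogonal for $\langle\cdot,\cdot\rangle$. For each $i$, choose $u$ with $\langle u,w_i\rangle=1$ and $\langle u,w_j\rangle=0$ for $j\ne i$. Claim~\ref{cl:minimum} then gives $\langle w_i,w_i\rangle\le1$.

At most $p$ of the numbers $\langle w_i,w_i\rangle$ are positive, and their sum is $p$. So exactly $p$ of them equal $1$, and any others vanish. A null vector orthogonal to a positive $p$-plane is zero. Thus $k=p$, and the image of $H$ is a positive $p$-plane.

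Since $\mu_\delta$ has full support, the image of $H$ is the span of the vectors $u_\theta$. Hence $\hL$ spans the subspace $\mb{R}y\oplus{\rm Im}\,H$, which has signature $(p,1)$. It defines an invariant totally geodesic copy of $\mb{H}^p$, on which $\Gamma$ acts convex cocompactly with critical exponent $p-1$. The limit set of such a group has Hausdorff dimension $p-1$ by Sullivan \cite{Su}, so it is the whole sphere by Tukia \cite{Tu}. Therefore the action on $\mb{H}^p$ is cocompact.
\end{proof}

\end{document}
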